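\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label=(\roman*),topsep=2pt,itemsep=0pt}

\begin{document}

\title{Generic irreducibility and absence of eigenvalues\\ under Riemannian coverings}
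\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\colon M_2\to M_1$ be a normal covering of a closed manifold of dimension at least two. We prove that, for a generic Riemannian metric on $M_1$, every $L^2$-eigenspace of the Laplacian on $M_2$ is an irreducible real representation of the deck group. For finite sheeted coverings, this is a conjecture stated by Zelditch in 1990. For infinite sheeted coverings, it means that there are no eigenvalues at all, whatever the group. The same holds within each conformal class, and for Schr\"odinger operators with generic potential. We also prove generic irreducibility for actions of compact Lie groups with a free orbit and of cohomogeneity at least two, and a version of Rellich's perturbation theorem for eigenvalues on covering spaces, which need not be isolated.
\end{abstract}

\section{Introduction}

The symmetries of a Riemannian manifold act on the eigenspaces of its Laplacian and force some eigenvalues to be multiple. One expects that there is no further degeneracy, unless the metric is chosen in a special way. We study this expectation for the deck group of a covering. When the group is infinite, the question becomes whether the covering space has square-integrable eigenfunctions at all.

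Let $p\colon M_2\to M_1$ be a normal Riemannian covering with deck group $\Gamma$, where $M_1$ is closed. Suppose first that $\Gamma$ is infinite. Then the lift of a Schr\"odinger operator on $M_1$ has no eigenvalues of finite multiplicity. Polymerakis \cite[Corollaries 1.3 and 1.4]{Pol} proved this for a large class of differential operators over arbitrary base manifolds. Eigenvalues of infinite multiplicity can occur, as Kobayashi, Ono and Sunada \cite{KOS} showed. They have been excluded under special geometric assumptions, for instance for periodic potentials on Euclidean space \cite{Thomas}, for periodic metrics with a reflection symmetry \cite{Friedlander}, and on certain Hadamard manifolds \cite{DG,BMP}. For periodic operators on $\R^n$, their absence is the content of \cite[Conjecture 6.13]{Kuchment}. Generic absence of eigenvalues was obtained recently for periodic graphs \cite{FK} and for periodic coefficient tensors \cite{Tensors}. In both cases $\Gamma$ is free abelian, so that Floquet theory is available.

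Suppose now that $\Gamma$ is finite. If it is trivial, then the spectrum is generically simple, by the theorems of Albert \cite{Albert} and Uhlenbeck \cite{Uhlenbeck}. In general, the most one can ask for is that each real eigenspace be irreducible under $\Gamma$. Zelditch \cite{Zelditch} stated the conjecture that this holds for generic invariant metrics, and proved it when no irreducible real representation of $\Gamma$ has dimension greater than $\dim M_2$. The corresponding statement is known for free actions of tori \cite{JZ,CJLS}, and it has been studied for homogeneous spaces in \cite{Schueth,PR}.

We settle the generic problem in both situations, with no condition on the group. Manifolds are connected, without boundary and of dimension $n\geq2$. Eigenfunctions are real and square-integrable. A property holds \emph{generically} if it holds on a residual set with respect to the $C^\infty$ topology.

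\begin{theorem}\label{infinite}
Let $p\colon M_2\to M_1$ be an infinite sheeted normal covering of a closed manifold. Then the lift to $M_2$ of each of the following operators has no eigenvalues:
\begin{enumerate}
\item the Laplacian of a generic Riemannian metric on $M_1$,
\item the Laplacian of a generic metric in any given conformal class on $M_1$,
\item the operator $\Delta+V$, for any given metric and a generic $V\in C^\infty(M_1)$.
\end{enumerate}
\end{theorem}

Thus the universal covering space of a generic closed Riemannian manifold with infinite fundamental group has purely continuous spectrum. Equivalently, its integrated density of states is continuous. Since negative curvature is an open condition, this includes generic negatively curved closed manifolds of every dimension, with no pinching assumption. The result concerns generic data only, and makes no assertion about singular continuous spectrum.

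The next theorem contains Zelditch's conjecture. The action is allowed to have fixed points.

\begin{theorem}\label{finite}
Let a finite group $\Gamma$ act smoothly and effectively on a closed manifold. Then, for a generic invariant metric, all eigenspaces of the Laplacian are irreducible real representations of $\Gamma$. The same holds for a generic invariant metric conformal to a given one, and for $\Delta+V$ with any given invariant metric and a generic invariant potential $V$.
\end{theorem}

A normal covering is a principal bundle with discrete structure group. A variant of our argument applies to principal bundles with compact structure group, and somewhat more generally.

\begin{theorem}\label{lie}
Let a compact Lie group $G$ act smoothly on a closed manifold $M$. Assume that there is a free orbit and that $\dim M\geq\dim G+2$. Then, for a generic invariant metric, all eigenspaces of the Laplacian are irreducible real representations of $G$.
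\end{theorem}

The assumption of a free orbit cannot be omitted (Example \ref{casimir}).

Our last result describes how eigenvalues on a covering space move with the data. They may be embedded in continuous spectrum, so that ordinary analytic perturbation theory does not apply.

\begin{theorem}\label{rellich}
Let $p\colon M_2\to M_1$ be a normal covering of a closed manifold. Let $g_t$ and $V_t$ be metrics and potentials on $M_1$ depending affinely on $t\in[0,1]$, and let $S_t$ be the lift of $\Delta_{g_t}+V_t$. For all but countably many $t_0$, each eigenvalue of $S_{t_0}$ is the value at $t_0$ of a real-analytic function $\lambda\colon[0,1]\to\R$, such that $\lambda(t)$ is an eigenvalue of $S_t$ for every $t$. In particular, if one of the operators $S_t$ has no eigenvalues, then at most countably many of them have eigenvalues.
\end{theorem}

From this we deduce that Theorem \ref{infinite}(iii) also holds almost surely for random potentials (Corollary \ref{random}). It also gives information about each individual potential.

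\begin{corollary}\label{symmetric}
Let $M_1$ be a closed locally symmetric space of non-compact type, and let $V$ be the lift of any smooth function on $M_1$ to the universal covering space. Then $\Delta+tV$ has no eigenvalues, for all but countably many $t\in\R$.
\end{corollary}

As in \cite{Albert,BW,Zelditch}, the main task is to understand an eigenspace $E$ which no small perturbation splits. Consider the quadratic forms
\begin{equation}\label{twopoint}
E\ni f\longmapsto\sum_{\gamma\in\Gamma}f(\gamma x)f(\gamma y),\qquad x,y\in M_2 .
\end{equation}
First order perturbation theory shows that they are multiples of $\|f\|^2$ when $x=y$. For large groups this says little about $E$. The second order term is, essentially, the product of (\ref{twopoint}) with a Green's function. Rapidly oscillating potentials detect only the singularity of this product on the diagonal. Because the leading Taylor term of a solution is a harmonic polynomial, the singularity controls the whole Taylor series of (\ref{twopoint}) there. Unique continuation then shows that (\ref{twopoint}) is a multiple of $\|f\|^2$ for all $x$ and $y$, and this implies irreducibility. For infinite groups, we deal with the spectrum near the eigenvalue by discarding a subspace of small von Neumann dimension. The use of rapid oscillations in genericity proofs goes back to Henry \cite{Henry}, and to Pereira \cite{Pereira} for symmetric domains. The proof of Theorem \ref{rellich} combines the subharmonicity of determinants, due to Brown \cite{Brown}, with Siu's theorem on Lelong numbers \cite{Siu}.

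Section \ref{prelim} collects background material. In Section \ref{stable section} we introduce stable eigenvalues and derive the second order condition which they satisfy. Theorems \ref{infinite} and \ref{finite} are proved together in Section \ref{irr section}, and Theorem \ref{lie} in Section \ref{lie section}. Section \ref{rellich section} is devoted to Theorem \ref{rellich}, and Section \ref{applications} to consequences and examples.

\section{Preliminaries}\label{prelim}

Except in Section \ref{lie section}, $\Gamma$ is a discrete group acting smoothly, effectively, properly discontinuously and cocompactly on a manifold $M$ of dimension $n$. We denote by $\cV$ the Fr\'echet space of invariant smooth functions on $M$. Metrics are assumed to be invariant, and the Laplacian is non-negative. For $V\in\cV$, the Schr\"odinger operator $S=\Delta+V$ is self-adjoint on the Sobolev space $H^2(M)$.

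The fixed point set of a non-trivial isometry has measure zero. Hence $\Gamma$ acts freely on a set of full measure, and $L^2(M)=\ell^2(\Gamma)\otimes L^2(F)$ for a relatively compact measurable fundamental domain $F$. The \emph{von Neumann trace} of a positive bounded equivariant operator $T$ is $\tr_\Gamma T:=\tr(1_FT1_F)$. The \emph{dimension} $\dim_\Gamma$ of a closed invariant subspace is the trace of the projection onto it. It is positive unless the subspace is zero, and it is preserved by bounded equivariant isomorphisms. For finite $\Gamma$, it is the ordinary dimension divided by $\#\Gamma$.

The \emph{rank} $\rk T$ of a bounded equivariant operator $T\colon E\to E'$ is the dimension of the closure of its image, and
\[
\dim_\Gamma E=\dim_\Gamma\ker T+\rk T .
\]
We refer to \cite{Atiyah} and \cite[Chapter 1]{Luck}. These facts carry over to real Hilbert spaces by complexification.

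Let $0<\dim_\Gamma E<\infty$. An operator on $E$ is called \emph{scalar} if it is a multiple of the identity. For a bounded, symmetric, equivariant operator $T$ on $E$, set
\[
\rho(T):=\inf_{c\in\R}\rk(T-c),\qquad T^\circ:=T-\frac{\tr_\Gamma T}{\dim_\Gamma E}.
\]
Note that $\rho(aT+c)=\rho(T)$ for $a\neq0$, and that $T\mapsto T^\circ$ is norm continuous.

\begin{lemma}\label{rho}
If $T_j\to T$ in norm, then $\rho(T)\leq\liminf\rho(T_j)$. If $\rho(T)=0$, then $T$ is scalar.
\end{lemma}

\begin{proof}
We may assume that $\rk(T_j-c_j)\to r:=\liminf\rho(T_j)$ and that $r<\dim_\Gamma E$. Then $c_j$ is eventually an eigenvalue of $T_j$, so we may also assume that $c_j\to c$. Given $a>0$, the operator $T_j-c_j$ is eventually injective on the spectral subspace on which $|T-c|\geq a$. This subspace therefore has dimension at most $r$. Letting $a\to0$ gives $\rk(T-c)\leq r$. The second statement follows by taking $T_j=T$.
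\end{proof}

Let $\nu_S(I):=\tr_\Gamma1_I(S)$, so that $\nu_S(\{\lambda\})=\dim_\Gamma\ker(S-\lambda)$. If $S+c\geq1$, then $(S+c)^{-n}$ is bounded from $L^2(M)$ to $L^\infty(M)$, by the local elliptic estimates. Hence
\begin{equation}\label{traceclass}
\tr_\Gamma(S+c)^{-2n}<\infty,
\end{equation}
and $\nu_S$ is a locally finite measure. The same estimates, summed over $\Gamma$, give
\begin{equation}\label{elliptic}
\sum_{\gamma\in\Gamma}\|f\circ\gamma\|_{C^k(N)}^2\leq C\|f\|^2
\end{equation}
for all $f$ in the image of $1_I(S)$. Here $I$ is bounded, $N\subset M$ is compact, and $C$ depends on $S$, $I$, $N$ and $k$.

\begin{lemma}\label{usc}
Suppose that the metrics and potentials of $S_j$ converge to those of $S$, and that $\lambda_j\to\lambda$. Then $\limsup\nu_{S_j}(\{\lambda_j\})\leq\nu_S(\{\lambda\})$.
\end{lemma}

\begin{proof}
The number $N_S(r):=\nu_S((-\infty,r])$ is the maximal dimension of a closed invariant subspace of $L^2(M)$, contained in $H^1(M)$, on which the Rayleigh quotient of $S$ is at most $r$. Indeed, $1_{(-\infty,r]}(S)$ is injective on any such subspace. Comparing Rayleigh quotients, we get $N_S(r-\eps)\leq N_{S_j}(r)\leq N_S(r+\eps)$ for large $j$. Thus $\nu_{S_j}(\{\lambda_j\})$ is eventually at most $N_S(\lambda+2\eps)-N_S(\lambda-2\eps)$, for each $\eps>0$.
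\end{proof}

A non-zero closed invariant subspace is \emph{irreducible} if it has no proper non-zero closed invariant subspace. The following fact is classical.

\begin{lemma}\label{noirr}
If $L^2(M)$ has an irreducible subspace $E$, then $\Gamma$ is finite.
\end{lemma}

\begin{proof}
By the spectral theorem, symmetric equivariant operators on $E$ are scalar. Applying this to $T^*T$ and $TT^*$, we see that the bounded equivariant operators on $E$ form a normed division algebra, which is finite dimensional by the Gelfand--Mazur theorem. Hence the complexification of $E$ contains an irreducible unitary representation $\pi$, and $\pi$ embeds in $\ell^2(\Gamma)$.

Let $(e_i)$ be an orthonormal basis for $\pi$. By the orthogonality relations \cite[14.3.3]{Dixmier}, the functions $\sqrt d\,\langle\pi(\cdot)e_i,e_j\rangle$ are orthonormal in $\ell^2(\Gamma)$, for some $d>0$. Evaluating them at the identity and using Bessel's inequality, we obtain $\dim\pi\leq1/d$. Summing their squared norms now gives $d\cdot\#\Gamma\cdot\dim\pi=(\dim\pi)^2$.
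\end{proof}

We will also use Aronszajn's unique continuation theorem \cite{Aronszajn}: a solution of $Sf=\lambda f$ on a connected manifold, which vanishes to infinite order at a point, is identically zero.

\section{Stable eigenvalues}\label{stable section}

For an eigenvalue $\lambda$ of $S$, we write
\[
A:=S-\lambda,\qquad E:=\ker A,\qquad\delta:=\dim_\Gamma E,
\]
and denote by $P$ the projection onto $E$. We call $\lambda$ \emph{stable} if for every $W\in\cV$ there are $s_t\in\R$ and $U_t\in\cV$, defined for small $t>0$, such that
\begin{equation}\label{stable}
s_t\to0,\qquad\|U_t-(tW-s_t)\|_\infty=o(t),\qquad\dim_\Gamma\ker(A+U_t)\to\delta,
\end{equation}
as $t\to0$. The error term allows us to treat conformal changes together with changes of the potential.

We consider three families of operators, each parametrized by a completely metrizable space:
\begin{enumerate}
\item the Laplacians of all invariant metrics,
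\item the Laplacians of the metrics $e^{2\varphi}g$, with $\varphi\in\cV$ and $g$ fixed,
\item the operators $\Delta_g+V$, with $V\in\cV$ and $g$ fixed.
\end{enumerate}

\begin{proposition}\label{generic stable}
For a generic member of the first or second family, all positive eigenvalues are stable. For a generic member of the third family, all eigenvalues are stable.
\end{proposition}

\begin{proof}
For a compact interval $I$ with rational endpoints, let $m_I(S):=\max_{\lambda\in I}\nu_S(\{\lambda\})$. By Lemma \ref{usc}, $m_I$ is upper semicontinuous on the family, and therefore its points of continuity form a residual set. Let $S$ be a point of continuity of all the functions $m_I$, and let $\lambda$ be an eigenvalue of $S$. Choose $I\ni\lambda$ with $\nu_S(I\smallsetminus\{\lambda\})<\delta$, so that $m_I(S)=\delta$.

If $S_t\to S$ in the family, then there are $\lambda_t\in I$ with $\dim_\Gamma\ker(S_t-\lambda_t)\to\delta$. By Lemma \ref{usc} and the choice of $I$, the difference $s_t:=\lambda_t-\lambda$ tends to zero. In the third family, we obtain (\ref{stable}) from $S_t:=S+tW$.

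In the other two families, assume that $\lambda>0$. There exists $\varphi\in\cV$ with
\[
\tfrac{n-2}{2}\Delta\varphi+2\lambda\varphi=-W .
\]
This is clear for $n=2$. For $n\geq3$, take the Laplace transform of the heat flow of the bounded invariant function $W$. Let $S_t$ be the Laplacian of $e^{2t\varphi}g$, and let $\psi_t:=e^{(n-2)t\varphi/2}$. Then
\[
e^{2t\varphi}\psi_t\,S_tf=\Big(\Delta-\frac{\Delta\psi_t}{\psi_t}\Big)(\psi_tf).
\]
Thus multiplication by $\psi_t$ maps $\ker(S_t-\lambda_t)$ isomorphically onto $\ker(A+U_t)$, where
\begin{equation}\label{conformal}
U_t:=\lambda-\lambda_te^{2t\varphi}-\frac{\Delta\psi_t}{\psi_t}=tW-s_t+O(t^2+t|s_t|).
\end{equation}
This proves (\ref{stable}).
\end{proof}

Since $\lambda$ need not be isolated, its reduced resolvent may be unbounded. For $\eps>0$, let $Q$ and $R$ be the spectral projections of $A$ onto $\{0<|A|<\eps\}$ and $\{|A|\geq\eps\}$, respectively, and set
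\[
\cG_\eps:=A^{-1}R,\qquad\eta(\eps):=\tr_\Gamma Q .
\]
Then $\cG_\eps$ is bounded, and $\eta(\eps)\to0$ as $\eps\to0$. For $U\in\cV$ with $\|U\|_\infty<\eps$, the operator $R(A+U)R$ is invertible on the image of $R$. We may therefore form the Schur complement
\[
F_\eps(U):=PUP-PUR\,\big(R(A+U)R\big)^{-1}RUP,
\]
which is a bounded, symmetric, equivariant operator on $E$.

\begin{lemma}\label{schur}
We have $\rk F_\eps(U)\leq\delta-\dim_\Gamma\ker(A+U)+\eta(\eps)$.
\end{lemma}

\begin{proof}
The space $E':=\ker(A+U)\cap\ker Q$ has dimension at least $\dim_\Gamma\ker(A+U)-\eta(\eps)$. Any $f\in E'$ satisfies $f=Pf+Rf$. Applying $R$ and $P$ to $(A+U)f=0$, we find
\[
Rf=-\big(R(A+U)R\big)^{-1}RUPf,\qquad F_\eps(U)Pf=0 .
\]
Hence $P$ maps $E'$ injectively into the kernel of $F_\eps(U)$.
\end{proof}

\begin{proposition}\label{second order}
If $\lambda$ is stable, then $\rho(PW\cG_\eps WP)\leq\eta(\eps)$ for all $W\in\cV$ and $\eps>0$.
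\end{proposition}

\begin{proof}
Choose $s_t$ and $U_t$ as in (\ref{stable}), and fix $\eps$. By Lemma \ref{schur},
\[
\limsup_{t\to0}\rho(F_\eps(U_t))\leq\eta(\eps).
\]
Since $RP=0$, we have $RU_tP=tRWP+o(t)$ in norm. It follows that
\[
F_\eps(U_t)=-s_t+tPWP+o(t).
\]
Adding $s_t$, dividing by $t$ and using Lemma \ref{rho}, we get $\rho(PWP)\leq\eta(\eps)$. As $\eps$ is arbitrary, $PWP$ is scalar. This holds for every element of $\cV$, so $PU_tP$ is scalar as well. Finally,
\[
t^{-2}\big(PU_tP-F_\eps(U_t)\big)\longrightarrow PW\cG_\eps WP
\]
in norm, and another application of Lemma \ref{rho} completes the proof.
\end{proof}

\section{Irreducibility of stable eigenspaces}\label{irr section}

\subsection{The two-point function}

We keep the notation of the previous section. For $x\in M$, define
\[
u(x)\colon E\to\ell^2(\Gamma),\qquad(u(x)f)(\gamma):=f(\gamma x).
\]
By (\ref{elliptic}), $u(x)$ is bounded and depends smoothly on $x$ in the operator norm. It intertwines the action on $E$ with left translation. Let $K(x,y)$ be the symmetric part of $u(x)^*u(y)$, that is, the symmetric equivariant operator on $E$ with
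\[
\langle K(x,y)f,f\rangle=\sum_{\gamma\in\Gamma}f(\gamma x)f(\gamma y).
\]
Both $K$ and $K^\circ$ are smooth, symmetric in $(x,y)$, and annihilated by $A$ in each variable.

\begin{lemma}\label{criterion}
Suppose that $K^\circ(x,\cdot)$ vanishes to infinite order at $x$, for all $x$ in some non-empty open set. Then $E$ is irreducible.
\end{lemma}

\begin{proof}
Apply Aronszajn's theorem to $\langle K^\circ(x,y)f,f\rangle$, first in $y$ and then in $x$. It follows that $K(x,y)$ is scalar for all $x,y\in M$.

Assume that $E$ is the orthogonal sum of non-zero closed invariant subspaces $E_1$ and $E_2$, and choose unit vectors $f_i\in E_i$. Fix $x\in M$ and set $v_i:=u(x)f_i$. If $r(\gamma)$ denotes right translation by $\gamma$, then
\[
\langle v_i,r(\gamma)v_i\rangle=\langle K(x,\gamma x)f_i,f_i\rangle
\]
does not depend on $i$. Hence $r(\gamma)v_2\mapsto r(\gamma)v_1$ extends to a partial isometry of $\ell^2(\Gamma)$ which commutes with right translations. By the commutation theorem, such an operator is a weak limit of linear combinations of left translations. Therefore $v_1$ lies in the closed span of the left translates of $v_2$, and thus in the closure of $u(x)E_2$.

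On the other hand, $u(x)^*u(x)=K(x,x)$ is scalar, so $v_1$ is orthogonal to $u(x)E_2$. We conclude that $v_1=0$. Since $x$ was arbitrary, $f_1=0$, a contradiction.
\end{proof}

\subsection{Rapidly oscillating potentials}

Let $D\subset M$ be a coordinate ball whose translates are pairwise disjoint. For $\chi\in C_c^\infty(D)$, a constant covector $\xi\neq0$ and $\tau\geq1$, let $W_\tau\in\cV$ be the function which vanishes outside $\Gamma D$ and is given on $D$ by
\[
W_\tau(x)=\chi(x)\cos(\tau\,\xi\cdot x).
\]
Let $\cG_0$ be a real, properly supported parametrix of $A$ on $D$. It is a classical pseudodifferential operator of order $-2$ with principal symbol $|\xi|_x^{-2}$, and $T:=A\cG_0-1$ has a smooth kernel \cite[Section 18.1]{Hormander}. We denote by $\cG_0(x,y)$ the locally integrable kernel of $\cG_0$. Integrals are taken with respect to the Riemannian measure.

\begin{lemma}\label{local}
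For any fixed $\eps>0$, we have
\[
PW_\tau\cG_\eps W_\tau P=\int_D\int_D\cG_0(x,y)W_\tau(x)W_\tau(y)K(x,y)+O(\tau^{-\infty})
\]
in the operator norm.
\end{lemma}

\begin{proof}
We let $\cG_0$ and $T$ act on all translates of $D$ simultaneously. Let $f\in E$ be a unit vector, and set $v:=W_\tau f$ and $\Pi:=P+Q$. Then $\cG_0v\in H^2(M)$ and $A\cG_0v=v+Tv$. Since $\cG_\eps A=1-\Pi$ on $H^2(M)$, we obtain
\[
\langle\cG_\eps v,v\rangle=\langle\cG_0v,v\rangle-\langle\cG_0v,\Pi v\rangle-\langle\cG_\eps Tv,v\rangle .
\]
For $f'$ in the image of $\Pi$, integration by parts and (\ref{elliptic}) give
\[
|\langle v,f'\rangle|\leq C_k\tau^{-k}\sum_{\gamma}\|f\circ\gamma\|_{C^k(\supp\chi)}\|f'\circ\gamma\|_{C^k(\supp\chi)}\leq C_k'\tau^{-k}\|f'\| .
\]
Hence $\|\Pi v\|=O(\tau^{-\infty})$. In the same way, $\|Tv\|=O(\tau^{-\infty})$. These bounds are uniform in $f$, and $\|v\|$ and $\|\cG_0v\|$ are uniformly bounded. It remains to observe that $\langle\cG_0v,v\rangle$ is the value at $f$ of the quadratic form of the double integral.
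\end{proof}

\begin{proposition}\label{symbol}
Suppose that $K^\circ(x,\cdot)$ has finite order of vanishing at $x$, for some $x\in D$. Then there are $j\geq0$, $\chi$, $\xi$ and an operator $B=B^\circ\neq0$ on $E$, all independent of $\eps$, such that
\[
\tau^{j+2}\,(PW_\tau\cG_\eps W_\tau P)^\circ\longrightarrow B
\]
in norm as $\tau\to\infty$, for every $\eps>0$.
\end{proposition}

\begin{proof}
Let $j$ be the least order of vanishing which occurs in $D$. By Taylor's formula,
\[
K^\circ(x,y)=\sum_{|\alpha|=j}(y-x)^\alpha k_\alpha(x,y)
\]
on $D\times D$, with smooth operator valued functions $k_\alpha=k_\alpha^\circ$. Consider the homogeneous polynomials
\[
h_x(z):=\sum_{|\alpha|=j}z^\alpha k_\alpha(x,x).
\]
They are not all zero. Since $K^\circ(x,y)=K^\circ(y,x)$, they are even, and so is $j$. The term of lowest degree in the equation $AK^\circ(x,\cdot)=0$ at $x$ reads
\begin{equation}\label{harmonic}
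g^{ab}(x)\,\partial_{z^a}\partial_{z^b}h_x=0 .
\end{equation}

The kernel $(y-x)^\alpha\cG_0(x,y)$ defines a classical pseudodifferential operator of order $-2-j$, with principal symbol $(-i\partial_\xi)^\alpha|\xi|_x^{-2}$. Applying these operators to oscillating functions, we get
\begin{equation}\label{oscillating}
\int_D\cG_0(x,y)K^\circ(x,y)\chi(y)e^{\pm i\tau\xi\cdot y}
=\tau^{-2-j}e^{\pm i\tau\xi\cdot x}\chi(x)\,\sigma(x,\pm\xi)+O(\tau^{-3-j}),
\end{equation}
uniformly for $x\in\supp\chi$, where $\sigma(x,\xi):=h_x(-i\partial_\xi)|\xi|_x^{-2}$. Here we use the standard expansion for scalar amplitudes, which is uniform on bounded subsets of $C_c^\infty(D)$. It extends to the amplitudes $k_\alpha(x,\cdot)\chi$ by testing against linear functionals of norm one.

The symbol $\sigma$ is given by Hobson's formula
\begin{equation}\label{hobson}
\sigma(x,\xi)=(2i)^j\,j!\;\frac{h_x(\xi^\sharp)}{|\xi|_x^{2+2j}},
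\end{equation}
where $\xi^\sharp$ is the vector dual to $\xi$ at $x$. To verify it, recall that the homogeneous scalar solutions of (\ref{harmonic}) of degree $j$ are spanned by the polynomials $(\zeta\cdot z)^j$, with $\zeta$ a complex null covector. In the direction $\zeta$, the function $|\xi|_x^2$ is affine with derivative $2\zeta\cdot\xi^\sharp$, which gives (\ref{hobson}).

Now insert (\ref{oscillating}) into Lemma \ref{local}. The terms containing $e^{\pm2i\tau\xi\cdot x}$ contribute $o(\tau^{-2-j})$, and $\sigma$ is real and even in $\xi$. We obtain the asserted convergence, with
\[
B=\frac12\int_D\chi(x)^2\sigma(x,\xi).
\]
By (\ref{hobson}), there are $x_0\in D$ and $\xi\neq0$ with $\sigma(x_0,\xi)\neq0$. Then $B\neq0$ for any non-zero $\chi$ supported sufficiently close to $x_0$.
\end{proof}

\begin{theorem}\label{main}
The eigenspace of a stable eigenvalue is irreducible. Consequently, for a generic member of any of the three families of Section \ref{stable section}, all eigenspaces are irreducible.
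\end{theorem}

\begin{proof}
Assume that $\lambda$ is stable and $E$ is not irreducible. By Lemma \ref{criterion}, Proposition \ref{symbol} applies. From Lemma \ref{rho} and Proposition \ref{second order}, we obtain
\[
\rho(B)\leq\liminf_{\tau\to\infty}\rho(PW_\tau\cG_\eps W_\tau P)\leq\eta(\eps).
\]
Since $B$ does not depend on $\eps$, it follows that $\rho(B)=0$. Thus $B$ is scalar, which contradicts $B=B^\circ\neq0$.

The second statement follows from Proposition \ref{generic stable}, except for the eigenvalue zero of the Laplacian. But a square-integrable harmonic function on a complete manifold is constant, so this eigenspace, if present, is a line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
This is Theorem \ref{main} for finite $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Apply Theorem \ref{main} to the action of the deck group on $M_2$, and use Lemma \ref{noirr}.
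\end{proof}

\section{Compact Lie groups}\label{lie section}

Let $G$ and $M$ be as in Theorem \ref{lie}. In view of Theorem \ref{finite}, we may assume that $\dim G\geq1$, and hence that $n\geq3$. For an eigenspace $E$ of an invariant metric, define $u$ and $K$ as before, replacing the sum over $\Gamma$ by the Haar integral over $G$, and define $K^\circ$ using the ordinary trace. Lemma \ref{criterion} remains valid with the same proof.

Invariant potentials cannot oscillate along the orbits, so the argument of Proposition \ref{symbol} no longer suffices. We use perturbations of the metric instead, and gain two derivatives of $K$ at a time.

For a compact interval $I$ with rational endpoints, the largest multiplicity of an eigenvalue in $I$ is an upper semicontinuous, integer valued function of the metric. For a generic invariant metric $g_0$, each of these functions is therefore constant near $g_0$. Fix such a $g_0$ and a positive eigenvalue, and choose $I$ so that it contains this eigenvalue in its interior and contains no other. Then there is an open neighborhood $\cO$ of $g_0$, such that each $g\in\cO$ has exactly one eigenvalue in $I$. This eigenvalue is positive and has constant multiplicity. Along smooth curves in $\cO$, both the eigenvalue and its eigenspace $E_g$ vary smoothly \cite{Kato}.

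We call a quadratic form on $C^\infty(M)$ \emph{negligible} if, for every $g\in\cO$, its restriction to $E_g$ is a multiple of the squared $L^2$-norm of $g$. The multiple may depend on $g$.

By the slice theorem, a free orbit has a neighborhood of the form $G\times D$, where $D$ is a Euclidean ball of dimension at least two and $G$ acts by left multiplication. Let $\mu$ be the product of Haar measure and Lebesgue measure. Let $X$ be the sum of a left-invariant vector field on $G$ and a constant vector field on $D$. It is invariant, and divergence free with respect to $\mu$. For $\chi\in C_c^\infty(D)$, set
\[
q_{a,b}[\chi](f):=\int_{G\times D}\chi\,X^af\,X^bf\,d\mu .
\]

\begin{proposition}\label{negligible}
All the forms $q_{a,b}[\chi]$ are negligible.
\end{proposition}

\begin{proof}
We use induction on the order $k:=a+b$. Let $g\in\cO$, denote its eigenvalue in $I$ by $\lambda$, and write $A=\Delta-\lambda$.

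For $k=0$, let $W$ be an invariant function, and make the conformal change leading to (\ref{conformal}). It gives, for each $f\in E_g$, functions $f_t\to f$ with $(A+U_t)f_t=0$. Taking the inner product with $f$ and dividing by $t$, we get $\langle Wf,f\rangle=\dot\lambda\|f\|^2$. Here and below, a dot denotes the derivative at $t=0$. Since $W$ is arbitrary, this settles the case $k=0$.

Assume the statement for orders less than $k$. By integration by parts, $q_{a,b}[\chi]-(-1)^bq_{k,0}[\chi]$ is negligible whenever $a+b=k$. Since $q_{0,k}=q_{k,0}$, this finishes the step if $k$ is odd.

Let $k\geq2$ be even. Because $\dim D\geq2$, there is a non-zero linear function $\theta$ on $D$ with $X\theta=0$. Choose $\beta\in C_c^\infty(D)$ equal to $|d\theta|_g^2$ on $\supp\chi$, set $w:=\beta\cos(\tau\theta)$, and define invariant metrics $g_t$, for small $t$, by
\[
g_t^{-1}:=\kappa_t^{-1}\big(g^{-1}+tw\,X\otimes X\big),\qquad\kappa_t:=\big(1+tw|X|_g^2\big)^{1/(n-2)}.
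\]
The volume element of $g_t$ is $\kappa_t$ times that of $g$. Let $f\mapsto f_t$ be a smooth family of linear isometries $E_g\to E_{g_t}$, equal to the identity at $t=0$. Then
\[
\Delta f_t-t\dive\big(w(Xf_t)X\big)=\lambda_t\kappa_tf_t,
\]
where $\Delta$ and $\dive$ refer to $g$. Differentiating, and using $X\theta=0$, we obtain
\[
A\dot f=\cos(\tau\theta)Lf+\dot\lambda f,\qquad L=\beta X^2+b_1X+b_0,
\]
with $b_0,b_1\in C_c^\infty(D)$ independent of $\tau$.

Let $P$ be the projection onto $E_g$. The inverse of $A$ on $E_g^\perp$, extended by zero, is a classical pseudodifferential operator with principal symbol $|\xi|^{-2}$. Hence, as $\tau\to\infty$,
\begin{equation}\label{fdot}
\dot f=P\dot f+\tau^{-2}|d\theta|^{-2}\cos(\tau\theta)Lf+O(\tau^{-3})
\end{equation}
in $L^2(M)$.

Let $q_\tau(\cdot,\cdot)$ be the symmetric bilinear form associated with $q_{k-2,0}[\chi\cos(\tau\theta)]$. As $k$ is even,
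\[
2q_\tau(v,f)=\int\cos(\tau\theta)\,v\,\big(X^{k-2}(\chi f)+\chi X^{k-2}f\big)\,d\mu .
\]
By the induction hypothesis, $q_\tau(f_t,f_t)=c_\tau(t)\|f\|^2$ for all $f\in E_g$, with $c_\tau(t)$ independent of $f$. Therefore the form $f\mapsto q_\tau(\dot f,f)$ is a multiple of $\|f\|^2$. Moreover, $c_\tau(0)=O(\tau^{-\infty})$ by integration by parts, and $2\langle\dot f,f\rangle=-\langle\dot\kappa f,f\rangle$ is bounded in $\tau$. Thus
\[
q_\tau(P\dot f,f)=c_\tau(0)\langle\dot f,f\rangle=O(\tau^{-\infty}).
\]
Together with (\ref{fdot}), this shows that
\[
\lim_{\tau\to\infty}2\tau^2q_\tau(\dot f,f)=\frac12\int|d\theta|^{-2}Lf\,\big(X^{k-2}(\chi f)+\chi X^{k-2}f\big)\,d\mu ,
\]
and that this limit is a multiple of $\|f\|^2$ on $E_g$. It differs from $q_{2,k-2}[\chi](f)$ by forms of order less than $k$. Since $g\in\cO$ was arbitrary, $q_{2,k-2}[\chi]$ is negligible, and hence so are all forms of order $k$.
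\end{proof}

\begin{proof}[Proof of Theorem \ref{lie}]
Consider the function $K$ of the eigenspace $E_{g_0}$. Letting $\chi$ concentrate at a point in $q_{0,k}[\chi]$, we see that $X^kK^\circ(x,\cdot)$ vanishes at $x$, for all $x\in G\times D$, all $k$ and all $X$ as above. The time one flows of these vector fields, applied to $x$, define coordinates centered at $x$, in which the flow lines through $x$ are straight. Hence $K^\circ(x,\cdot)$ vanishes to infinite order at $x$, and $E_{g_0}$ is irreducible by Lemma \ref{criterion}. This applies to every positive eigenvalue of $g_0$, and the eigenvalue zero is simple.
\end{proof}

\section{Eigenvalues along segments}\label{rellich section}

We return to the discrete group $\Gamma$, and work with complex valued functions. Let $g_t$ and $V_t\in\cV$ depend affinely on $t\in[a,b]$, and let $S_t=\Delta_{g_t}+V_t$.

\begin{proposition}\label{branches}
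For each $\delta>0$ there is a countable set $\Sigma_\delta\subset[a,b]$ with the following property. If $t_0\in[a,b]\smallsetminus\Sigma_\delta$ and $\dim_\Gamma\ker(S_{t_0}-\lambda_0)\geq\delta$, then there is a real-analytic function $\lambda$ on $[a,b]$, such that $\lambda(t_0)=\lambda_0$ and $\dim_\Gamma\ker(S_t-\lambda(t))\geq\delta$ for all $t$. If $S_t=S+tW$, then $|\lambda'|\leq\|W\|_\infty$.
\end{proposition}

Recall that the Lelong number of a plurisubharmonic function $\Phi$ at a point $q_0$ is
\[
\ell(q_0):=\liminf_{q\to q_0}\frac{\Phi(q)}{\log|q-q_0|}.
\]
Siu's theorem \cite{Siu} states that the sets $\{\ell\geq\delta\}$, with $\delta>0$, are closed complex analytic subsets of the domain of $\Phi$. We construct a function $\Phi$ whose Lelong numbers are the dimensions of the eigenspaces.

Conjugating $S_t$ by the square root of the volume density, we obtain self-adjoint operators $H_t$ on one Hilbert space $L^2(M)$, with common domain $H^2(M)$. They extend holomorphically, as bounded operators from $H^2(M)$ to $L^2(M)$, to an open rectangle $\Omega\subset\C$ around $[a,b]$. After adding a constant to $V_t$ and shrinking $\Omega$, we may assume that all $H_t$ are invertible, and that $H_t\geq1$ for real $t$. Define
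\[
e(w):=(1-w)\exp\Big(\sum_{i=1}^{2n-1}\frac{w^i}{i}\Big),\qquad\Theta(t,z):=e(zH_t^{-1}).
\]
The function $e(w)-1$ is divisible by $w^{2n}$, and $H_t^{-1}$ is the product of $H_a^{-1}$ with a holomorphic family of bounded operators. By (\ref{traceclass}) and H\"older's inequality, $\Theta-1$ is therefore holomorphic on $\Omega\times\C$, both in the operator norm and in the norm $\|T\|_1:=\tr_\Gamma|T|$. Set
\[
\Phi:=\tr_\Gamma\log|\Theta|,
\]
a function with values in $[-\infty,\infty)$.

\begin{lemma}\label{lelong}
The function $\Phi$ is plurisubharmonic. For real $t\in\Omega$ and any $z\in\C$, its Lelong number at $(t,z)$ equals $\dim_\Gamma\ker(H_t-z)$.
\end{lemma}

\begin{proof}
The first statement is due to Brown \cite{Brown}, and we recall the argument. For $s>0$, consider the smooth function $\Phi_s:=\frac12\tr_\Gamma\log\big((\Theta^*\Theta+s)/(1+s)\big)$. Along any complex line,
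\[
\partial\bar\partial\Phi_s=\frac s2\tr_\Gamma\big((\Theta^*\Theta+s)^{-1}(\partial\Theta)^*(\Theta\Theta^*+s)^{-1}\partial\Theta\big)\geq0 .
\]
If $C$ is a local bound for $\|\Theta^*\Theta-1\|_1$, then $\Phi_s+Cs$ decreases to $\Phi$ as $s$ decreases to zero. Since $\Phi(t,0)=0$, the limit is plurisubharmonic and not identically $-\infty$.

Let $q_0=(t_0,z_0)$ with $t_0$ real, and let $d:=\dim_\Gamma\ker(H_{t_0}-z_0)$. For $q$ near $q_0$, the restriction of $\Theta(q)$ to this kernel has norm at most $C|q-q_0|$. Hence the spectral projection of $|\Theta(q)|$ onto $[0,C|q-q_0|]$ has trace at least $d$. The trace of the positive part of $\log|\Theta|$ is locally bounded. It follows that $\Phi(q)\leq d\log|q-q_0|+C'$, and so $\ell(q_0)\geq d$.

Conversely, by the spectral theorem,
\[
\Phi(t_0,z)=\int\log|e(z/r)|\,d\nu_{S_{t_0}}(r).
\]
This subharmonic function of $z$ has Riesz measure $\nu_{S_{t_0}}$, so its Lelong number at $z_0$ is $d$. Restriction to a line cannot decrease the Lelong number, and therefore $\ell(q_0)\leq d$.
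\end{proof}

\begin{proof}[Proof of Proposition \ref{branches}]
By Siu's theorem, $Z:=\{\ell\geq\delta\}$ is an analytic subset of $\Omega\times\C$. By Lemma \ref{lelong}, its fibers over real $t$ are discrete subsets of $\R$. Let $\Sigma_\delta$ consist of those $t\in[a,b]$ over which $Z$ has an isolated point. This set is countable.

Let $(t_0,z_0)$ be a non-isolated point of $Z$, with $t_0$ real. The germ of $Z$ at this point is a finite union of irreducible curves, none of them vertical. Each has a Puiseux parametrization
\[
t=t_0+s^m,\qquad z=\sum_ja_js^j .
\]
Since $z$ is real whenever $s^m$ is real, both $a_j$ and $a_je^{\pi ij/m}$ are real. Thus $a_j=0$ unless $m$ divides $j$. We have shown, as in Rellich's classical argument \cite[Section II.6]{Kato}, that near $(t_0,z_0)$ the set $Z$ is a finite union of graphs of holomorphic functions $z(t)$, which are real for real $t$.

Next, we bound the slopes of these graphs. With $r:=\Real t$ and $\Imag z\neq0$, we have
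\[
\|(H_t-H_r)(H_r-z)^{-1}\|\leq C|\Imag t|\,\|H_r(H_r-z)^{-1}\|\leq2C|\Imag t|\,\frac{|z|}{|\Imag z|},
\]
with $C$ uniform for $t$ near $[a,b]$. If the right side is less than one, then $\Theta(t,z)$ is invertible, $\Phi(t,z)$ is finite, and $(t,z)\notin Z$. Hence $|\Imag z|\leq2C|z||\Imag t|$ on $Z$, which implies that
\begin{equation}\label{slope}
|z'(t)|\leq2C|z(t)|\qquad\text{for }t\in[a,b].
\end{equation}
If $S_t=S+tW$, the same reasoning gives $|z'(t)|\leq\|W\|_\infty$.

Finally, continue one of the graphs along the real axis. By (\ref{slope}), it has a finite limit at any endpoint of its interval of definition lying in $[a,b]$. The limit point belongs to $Z$ and is not isolated. Near it, our graph coincides with one of the finitely many local graphs, and so it extends past the endpoint. The graph is therefore defined on all of $[a,b]$, and Lemma \ref{lelong} completes the proof.
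\end{proof}

\begin{proof}[Proof of Theorem \ref{rellich}]
Apply Proposition \ref{branches} with $\delta=1/k$, for all $k\in\mathbb N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symmetric}]
The Laplacian of a symmetric space of non-compact type has no eigenvalues; see, for instance, \cite{BMP}. Hence the statement follows from Theorem \ref{rellich}, applied to the segments $-k\leq t\leq k$.
\end{proof}

\section{Applications and examples}\label{applications}

A residual set may be small in the sense of measure. Combining the preceding results, we show that this does not happen in Theorem \ref{infinite}(iii).

\begin{corollary}\label{random}
Let $p\colon M_2\to M_1$ be an infinite sheeted normal Riemannian covering of a closed manifold. Let $(W_j)$ span a dense subspace of $C^\infty(M_1)$, and let $(\omega_j)$ be independent real random variables with absolutely continuous laws, such that $V=\sum_j\omega_jW_j$ converges almost surely in $C^\infty(M_1)$. Then, almost surely, the lift of $\Delta+V$ has no eigenvalues.
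\end{corollary}

\begin{proof}
Let $Z_{k,r}$ be the set of $V\in\cV$ for which $\Delta+V$ has an eigenvalue in $[-r,r]$ whose eigenspace has dimension at least $1/k$. It is closed by Lemma \ref{usc}, and nowhere dense by Theorem \ref{infinite}. Therefore $Z_{k,k}$ is covered by the countably many Borel sets
\[
Y_W:=\{V\in Z_{k,k}:V+W\notin Z_{k,k+1}\},
\]
where $W$ ranges over the non-zero finite rational combinations of the $W_j$ with $\|W\|_\infty\leq1$. By Proposition \ref{branches}, including the bound on $\lambda'$, each line parallel to $W$ meets $Y_W$ in a countable set. Conditioning on the variables $\omega_j$ whose indices do not occur in $W$, and using Fubini's theorem, we conclude that $Y_W$ has probability zero.
\end{proof}

A closed manifold has only countably many finite sheeted coverings, so Theorem \ref{finite} applies to all of them at once.

\begin{corollary}\label{all finite}
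For a generic metric on a closed manifold $M_1$, the following hold for every finite sheeted Riemannian covering $p\colon M_2\to M_1$.
\begin{enumerate}
\item If $p$ is normal with $d$ sheets, then each eigenvalue of $M_2$ has multiplicity at most $2\sqrt d$.
\item If the monodromy action of $p$ is doubly transitive, then the spectrum of $M_2$ is simple.
\end{enumerate}
\end{corollary}

\begin{proof}
An irreducible complex representation of a group of order $d$ has dimension at most $\sqrt d$, and the complexification of an irreducible real one has at most two components. This proves (i). For (ii), write $M_2=H\backslash M$, where $M\to M_1$ is finite sheeted and normal with deck group $\Gamma$. The eigenspaces of $M_2$ are the spaces $E^H\cong\operatorname{Hom}_\Gamma(\R[\Gamma/H],E)$, with $E$ an eigenspace of $M$. By double transitivity, $\R[\Gamma/H]$ is the sum of two inequivalent absolutely irreducible representations. Since $E$ is irreducible, $\dim E^H\leq1$.
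\end{proof}

We close with two examples concerning the hypotheses. The first, of the kind found in \cite{KOS}, shows that the exceptional set in Theorem \ref{infinite} can be non-empty.

\begin{example}
Endow $M_2=\R^2\times(\R/\Z)$ with the metric $dx^2+dy^2+(dz-x\,dy)^2$. The maps $(x,y,z)\mapsto(x+1,y,z+y)$ and $(x,y,z)\mapsto(x,y+1,z)$ generate a free, cocompact, isometric action of $\Z^2$. The Laplacian is $-\partial_x^2-(\partial_y+x\partial_z)^2-\partial_z^2$. For any $a\in C_c^\infty(\R)$, the function
\[
f(x,y,z)=e^{2\pi iz}\int_\R a(s)\,e^{2\pi isy-\pi(x+s)^2}\,ds
\]
is square-integrable and satisfies $\Delta f=(2\pi+4\pi^2)f$.
\end{example}

The second shows that Theorem \ref{lie} fails for general effective actions, in any cohomogeneity.

\begin{example}\label{casimir}
Let $N=SU(3)$, and let $G$ be the group generated by the left and right translations of $N$. Let $G$ act on $M=N\times N'$, trivially on a closed manifold $N'$. The adjoint representation of $SU(3)$ is irreducible and non-trivial, so every invariant metric is a warped product over $N'$, whose fiber carries a bi-invariant metric. By separation of variables, two isotypic components of $L^2(N)$ with the same Casimir eigenvalue give rise to the same eigenvalues of $M$.

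For the highest weight $(a,b)$, the Casimir eigenvalue is proportional to $a^2+ab+b^2+3a+3b$. This equals $88$ both for $(0,8)$ and for $(4,5)$, and these two weights are not dual to each other. Hence every invariant metric on $M$ has reducible eigenspaces.
\end{example}

\end{document}
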